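\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{examplestar}{Example}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\op}{\operatorname}
\renewcommand{\epsilon}{\varepsilon}

\title{The Weinstein conjecture for geodesible vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{2}
\maketitle

\begin{abstract}
We use the $U$ map on embedded contact homology to determine which
closed oriented connected 3-manifolds carry a smooth geodesible vector
field with no closed orbit: they are exactly the $T^2$-bundles over
$S^1$. On every other such manifold, a smooth oriented foliation by
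geodesics therefore has a closed leaf, whatever the metric. Neither an
invariant volume form nor real analyticity is assumed. As part of the
proof we construct cross sections near invariant sets that contain no
closed orbit. We also treat manifolds with boundary, and flows with
finitely many closed orbits, all of which have irrational rotation
number.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Y$ be a closed oriented connected 3-manifold. Forms and vector
fields are $C^\infty$ unless we say otherwise. A vector field $X$ on
$Y$ is {\em geodesible\/} if there is a 1-form $\lambda$ with
\begin{equation}
\label{eqn:geodesible}
\lambda(X)=1,\qquad \iota_Xd\lambda=0.
\end{equation}
This holds if and only if the orbits of $X$ are unit speed geodesics of
some Riemannian metric, see \cite{gluck,sullivan} and
\cite[\S2]{rechtman}. Fix a positive volume form $\mu$. Then
\[
d\lambda=f\,\iota_X\mu,\qquad \lambda\wedge d\lambda=f\mu
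\]
for a smooth function $f$. The flow $\Phi_t$ of $X$ preserves
$\lambda$, and hence it preserves the three sets
\[
Y_+=\{f>0\},\qquad Z=\{f=0\},\qquad Y_-=\{f<0\}.
\]

\begin{examplestar}
Reeb vector fields of contact forms are geodesible. The geodesible
vector fields which preserve a volume form are exactly the Reeb vector
fields of stable Hamiltonian structures.
\end{examplestar}

\begin{examplestar}
A {\em Beltrami field\/}, or force-free field, on a Riemannian
3-manifold is a vector field parallel to its curl. Up to
reparametrization, the nonvanishing vector fields which are Beltrami
for some metric are the geodesible ones \cite[\S3]{rechtman}.
\end{examplestar}

\begin{examplestar}
If $Y$ is an invariant submanifold of a Reeb flow in any dimension,
then the restriction of the flow to $Y$ is geodesible.
\end{examplestar}

K.~Kuperberg's construction \cite{kuperberg} gives a nonvanishing
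vector field without closed orbits on every $Y$. In contrast, Taubes
\cite{taubes} proved the three-dimensional Weinstein conjecture, which
says that $X$ has a closed orbit if $Z$ is empty. Hutchings and Taubes
\cite{ht} showed that a geodesible vector field which preserves a
volume form has a closed orbit unless $Y$ is a $T^2$-bundle over $S^1$.
Rechtman \cite[Thm.\ B]{rechtman} reached the same conclusion without
an invariant volume form, but assuming that $X$ and $\lambda$ are real
analytic. The general smooth case is recorded as open by Cardona
\cite[\S1]{cardona}. Our main result settles it.

\begin{theorem}
\label{thm:main}
A closed oriented connected 3-manifold carries a geodesible vector
field with no closed orbit if and only if it is a $T^2$-bundle over
$S^1$.
\end{theorem}

The list of exceptions is longer than in the volume-preserving case,
where the monodromy must have trace at least $2$ by a theorem of
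Cardona and Rechtman \cite{cr}. Examples with arbitrary monodromy are
given in \S\ref{sec:warmup}.

The plan of the proof comes from \cite{ht}. Suppose that $X$ has no
closed orbit. Near $Z$ one replaces $\lambda$ by a closed form and
applies the Lefschetz formula. Away from $Z$ one uses the holomorphic
curves counted by the $U$ map on embedded contact homology (ECH). The
aim is to cut $Y$ into copies of $T^2\times I$.

The difficulty is to find a place to cut. In \cite{ht} the function $f$
can be taken to be invariant, and its regular levels are invariant
tori, which are collapsed to produce closed contact manifolds. In
\cite{rechtman} analyticity forces $Z$ to be a union of tori, unless it
is all of $Y$. In the smooth case we have no first integral, and we
have no a priori control of the frontier of $Z$. So we work with
arbitrary compact invariant sets. A {\em section\/} of a compact
invariant set $K$ is a closed 1-form $\theta$, defined near $K$, with
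$\theta(X)>0$ on $K$. We show that $Z$ always has a section, and we use
ECH to prove the following.

\begin{theorem}
\label{thm:section}
Let $X$ be a geodesible vector field on $Y$, and let $K$ be a compact
invariant subset of $\overline{Y_+}$ or of $\overline{Y_-}$. If $K$
contains no closed orbit, then $K$ has a section.
\end{theorem}

With these sections in hand, Theorem~\ref{thm:main} becomes a problem
about surface maps. We solve it by combining prime ends with the
Lefschetz formula, in the manner of Koropecki's work on aperiodic
continua \cite{koropecki}. The tori along which we finally cut need not
be invariant.

To prove Theorem~\ref{thm:section} for $K\subset\overline{Y_+}$, we
first change the sign of $\lambda\wedge d\lambda$ on $Y_-$, altering
the flow only in a compact subset of $Y_-$. We then approximate the
resulting form by contact forms. Their Reeb directions converge to that
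of $X$ along $K$, and their ECH spectral invariants stay bounded. If
$K$ had no section, we could arrange that some positive combination of
Reeb orbits near $K$ is nullhomologous near $K$. A holomorphic curve
through one of these orbits, with ends far from $K$, would then
contradict positivity of intersections.

Because no nondegeneracy is required of $d\lambda$, geodesible vector
fields can be doubled and blown up. This gives two further results. The
second is a counterpart of \cite[Thm.\ 1.2]{ht}.

\begin{theorem}
\label{thm:boundary}
Let $M$ be a compact oriented connected 3-manifold with nonempty
boundary. If $M$ carries a geodesible vector field which is tangent to
$\partial M$ and has no closed orbit, then $M\simeq T^2\times I$.
\end{theorem}

\begin{theorem}
\label{thm:two}
Let $X$ be a geodesible vector field on $Y$ with a finite, nonzero
number of embedded closed orbits. Suppose that for each of them, the
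linearized return map has eigenvalues $re^{\pm2\pi i\vartheta}$ with
$\vartheta$ irrational. Then there are exactly two embedded closed
orbits, and their complement is $T^2\times\R$. In particular $Y$ is
$S^3$, $S^1\times S^2$, or a lens space.
\end{theorem}

We do not address the number of closed orbits of a general geodesible
vector field.

\paragraph{The rest of the paper.}
In \S\ref{sec:ech} we extract the one statement about Reeb orbits that
we need from ECH. In \S\ref{sec:tools} we collect results on sections
and on fixed point indices. Theorem~\ref{thm:section} is proved in
\S\ref{sec:aperiodic}, and the other three theorems are proved in
\S\ref{sec:conclusion}.

\section{Review of embedded contact homology}
\label{sec:ech}

\subsection{The $U$ map and spectral invariants}

Let $\alpha$ be a nondegenerate contact form on $Y$, and let $J$ be a
generic $\alpha$-compatible almost complex structure on $\R\times Y$.
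An {\em orbit set\/} is a finite collection of embedded Reeb orbits
with positive integer multiplicities. Its {\em action\/} is its total
period. A {\em holomorphic current\/} is a finite sum of irreducible
$J$-holomorphic curves with positive integer multiplicities, asymptotic
to one orbit set at $+\infty$ and to another at $-\infty$. The first
orbit set has action at least that of the second. We call the action of
the first the {\em energy\/} of the current.

We use the following facts; see \cite{notes} or \cite[\S2]{cghhl} for
expositions.
\begin{description}
\item{(E1)} The group $ECH(Y,\xi)$, with $\Z/2$ coefficients, is the
homology of a complex generated by certain orbit sets. It has an
endomorphism $U$. For any $y\in Y$ not on a Reeb orbit, $U$ is induced
by a chain map counting holomorphic currents through $(0,y)$
\cite[\S2.5]{ht}. The group and the map depend only on the cooriented
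contact structure $\xi=\op{Ker}\alpha$, and $U\neq0$. These last
assertions follow from Taubes's isomorphism with Seiberg-Witten Floer
cohomology \cite{echswf} and from results of Kronheimer and Mrowka
\cite{km}.
\item{(E2)} A nonzero class $\sigma\in ECH(Y,\xi)$ has a spectral
invariant $c_\sigma(\alpha)<\infty$, defined for all contact forms for
$\xi$, with $c_\sigma(e^u\alpha)\le c_\sigma(\alpha)$ when $u\le0$. If
$\alpha$ is nondegenerate, then $\sigma$ is represented by a sum of
orbit sets each of action at most $c_\sigma(\alpha)$. See \cite{qech}.
\item{(E3)} For fixed $\alpha$ and $J$, a sequence of holomorphic
currents of energy at most $L$ has a subsequence which converges to a
holomorphic current of energy at most $L$. The convergence holds as
currents, and as point sets on compact subsets. See
\cite[\S5]{notes}.
\end{description}

\subsection{Nullhomologous Reeb links}

The use of $U$ to find a holomorphic curve through every point appears
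in \cite{cdr}. What we need is that the energy bound is uniform in the
contact form.

\begin{proposition}
\label{prop:link}
For each contact form $\alpha_0$ on $Y$ there is a number $L$ with the
following property. Let $\alpha$ be a nondegenerate contact form which
some diffeomorphism pulls back to $e^u\alpha_0$ with $u\le0$. Let
$N\subset Y$ be an open set which meets no Reeb orbit of $\alpha$ of
period at most $L$. If $c_1,\ldots,c_k$ are Reeb orbits in $N$, with
$k\ge1$, and if $w_1,\ldots,w_k>0$, then
\[
\sum_jw_j[c_j]\neq0\in H_1(N;\R).
\]
\end{proposition}

\begin{proof}
Choose $\sigma$ with $U\sigma\neq0$ and let $L=c_\sigma(\alpha_0)$. We
may assume that $\alpha=e^u\alpha_0$. Pick $y\in c_1$ and points
$y_i\to y$ which lie on no Reeb orbit, and take $J$ generic for all of
the $y_i$. By (E1) and (E2), a holomorphic current of energy at most
$L$ passes through each $(0,y_i)$. By (E3), there is then an
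irreducible holomorphic curve $C$ through $(0,y)$ whose ends are at
Reeb orbits of period at most $L$.

These orbits are outside of $N$. So the projection of $C$ to $Y$
defines, by intersection, a linear functional on $H_1(N;\R)$. Its value
on $[c_j]$ is the intersection number of the distinct holomorphic
curves $C$ and $\R\times c_j$. This is nonnegative for all $j$ and
positive for $j=1$.
\end{proof}

\section{More about sections and return maps}
\label{sec:tools}

Fix $X$ and $\lambda$ satisfying \eqref{eqn:geodesible}, and a
Riemannian metric on $Y$. If $v$ is a nonzero vector, we write
$\hat v=v/|v|$.

\subsection{Criteria for a section}
\label{sec:criteria}

Suppose that the compact invariant set $K$ has a section $\theta$.
Restrict $\theta$ to a compact neighborhood $\Omega$ of $K$ with smooth
boundary on which $\theta(X)>0$. After perturbing $\theta$ to have
rational periods and rescaling, we have $\theta=dp$ for a map
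$p:\Omega\to\R/\Z$. We may assume that $0$ is a regular value of
$p|_{\partial\Omega}$. Then $\Sigma=p^{-1}(0)$ is a compact oriented
surface transverse to $X$, with $K\cap\Sigma$ in its interior.

Following the flow until $p$ has increased by $1$ defines a {\em return
map\/} $\phi$ between neighborhoods of $K\cap\Sigma$ in $\Sigma$. It
preserves the orientation and the form $d\lambda|_\Sigma$, whose zero
set is $Z\cap\Sigma$. The set $K$ is the mapping torus of
$\phi|_{K\cap\Sigma}$. By the {\em area\/} of a subset of $\Sigma$ we
mean the integral of $|d\lambda|$ over it.

The next two lemmas are versions of the criteria of Schwartzman
\cite{schwartzman} and Fried \cite{fried}. Criteria of this kind were
combined with holomorphic curves in \cite{cdhr}.

\begin{lemma}
\label{lem:average}
Suppose there are $T>0$ and a closed 1-form $\theta$ near $K$ whose
integral over $\Phi_{[0,T]}(y)$ is positive for all $y\in K$. Then $K$
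has a section.
\end{lemma}

\begin{proof}
Take $\int_0^T\Phi_t^*\theta\,dt$.
\end{proof}

\begin{lemma}
\label{lem:pseudo}
Suppose $K$ has no section. Let $N$ be an open neighborhood of $K$ and
let $\delta>0$. Then there are disjoint embedded closed curves
$c_1,\ldots,c_k$ in $N$, with $k\ge1$, and numbers $w_j>0$, such that:
\begin{description}
\item{(a)} Each $c_j$ lies within distance $\delta$ of $K$, and its
unit tangent vector is everywhere within $\delta$ of $\hat X$.
\item{(b)} $\sum_jw_j[c_j]=0$ in $H_1(N;\R)$.
\end{description}
\end{lemma}

\begin{proof}
Let $C-1$ be a Lipschitz constant for the maps $\Phi_t$ with
$0\le t\le1$. For small $\tau>0$, take a finite $\tau$-dense subset of
$K$. Make it the vertex set of a directed graph, with an edge from $y$
to $y'$ whenever $\op{dist}(\Phi_1(y),y')\le C\tau$. Realize this edge
by the orbit segment $\Phi_{[0,1]}(y)$ followed by the short geodesic
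to $y'$. If $\tau$ is small enough, then each simple directed cycle
gives a loop which is homotopic in $N$ to a smooth curve satisfying
(a). By general position we can take these finitely many curves to be
embedded and disjoint.

If $0$ is in the convex hull of their homology classes, we are done.
Otherwise some closed 1-form $\theta$ on $N$ has positive integral over
all of them. An orbit segment in $K$ of integer duration $T$ stays
uniformly $O(\tau)$-close to a directed path with $T$ edges, so the two
integrals of $\theta$ differ by a bounded amount. The path decomposes
into simple cycles and one simple path. Hence the integral tends to
$+\infty$ with $T$, uniformly in the segment. This contradicts
Lemma~\ref{lem:average}.
\end{proof}

\subsection{Cutting off $d\lambda$}

In \cite[\S5.3]{ht}, the form $d\lambda$ is cut off using coordinates
near invariant tori. We use duality instead. The last paragraph of the
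following proof is adapted from \cite[\S\S5.5--5.6]{ht}.

\begin{lemma}
\label{lem:cutoff}
Let $G\subset Y$ be an invariant open set, and let $\omega_G$ equal
$d\lambda$ on $G$ and zero elsewhere. For each $\epsilon>0$ there are a
smooth closed 2-form $\eta$ with compact support in $G$, and a
continuous 1-form $\nu$ on $Y$, such that
\[
|\nu|<\epsilon,\qquad d\nu=\omega_G-\eta
\]
in the sense of distributions. Moreover $\nu$ is smooth on any open set
on which $\omega_G$ is smooth.
\end{lemma}

\begin{proof}
Let $\mathcal D$ denote the space of smooth closed 2-forms with compact
support in $G$.

Claim: $\omega_G$ is in the $L^4$ closure of $\mathcal D$.

Proof of Claim: Let $a$ be an $L^{4/3}$ 1-form on $G$ with
$\int a\wedge\eta=0$ for all $\eta\in\mathcal D$. By the Hahn-Banach
theorem, it suffices to show that $\int_Ga\wedge d\lambda=0$. A current
which vanishes on all compactly supported closed forms is exact
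\cite[Thm.\ $17'$]{derham}. Thus $a=du$, with
$u\in W^{1,4/3}_{\rm loc}(G)$.

Let $u_m=\max(-m,\min(u,m))$. The function $u_m$ is bounded, and $du_m$
equals $a$ where $|u|<m$ and vanishes almost everywhere else. For
almost every $y\in G$ we have
\[
u_m(\Phi_1(y))-u_m(y)=\int_0^1du_m(X)(\Phi_t(y))\,dt.
\]
Integrate this over $G$ against the finite invariant signed measure
$f\mu$. The left side gives zero, and the right side gives
\[
\int_Gdu_m(X)\,f\mu=\int_Gdu_m\wedge d\lambda.
\]
The claim follows by dominated convergence as $m\to\infty$.

Now take $\eta_i\in\mathcal D$ converging to $\omega_G$ in $L^4$. Then
$\omega_G$ is closed, and its class lies in the image of $\mathcal D$
in $H^2(Y;\R)$. Fix elements of $\mathcal D$ representing a basis of
this image. By adding combinations of these with coefficients tending
to zero, we can arrange that $\omega_G-\eta_i$ is exact. Let $\nu_i$ be
its coexact primitive. Elliptic estimates show that $\nu_i\to0$ in
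$W^{1,4}$, and hence uniformly. Take $\eta=\eta_i$ and $\nu=\nu_i$ with
$i$ large. The last assertion is elliptic regularity for $d+d^*$.
\end{proof}

\begin{corollary}
\label{cor:Z}
The set $Z$ has a section.
\end{corollary}

\begin{proof}
Take $G=Y\setminus Z$, so that $\omega_G=d\lambda$. The form
$\lambda-\nu$ is smooth, it is positive on $X$ if $\epsilon$ is small,
and its derivative $\eta$ vanishes near $Z$.
\end{proof}

\subsection{Fixed point indices}

The following is the zeta function argument of \cite[Lem.\ 5.1]{ht}.

\begin{lemma}
\label{lem:zeta}
Let $\psi$ be an orientation-preserving homeomorphism of a closed
oriented connected surface of genus $g$, and let $\pi$ be a permutation
of $k\ge0$ objects. Suppose that for every $n\ge1$, the Lefschetz
number of $\psi^n$ is the number of fixed points of $\pi^n$. Then
either $(g,k)=(1,0)$, or $(g,k)=(0,2)$ and $\pi$ is the identity.
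\end{lemma}

\begin{proof}
Let $A$ be the automorphism of $H_1$ induced by $\psi$, and let $k_i$
be the cycle lengths of $\pi$. Computing the Lefschetz zeta function in
two ways gives
\[
\det(1-tA)\prod_i(1-t^{k_i})=(1-t)^2.
\]
Comparing degrees gives $2g+k=2$. A cycle of length two is impossible
because $1-t^2\neq(1-t)^2$.
\end{proof}

To apply this we need to know the index of a map at an end of an open
surface. Let $\Sigma$ be a compact oriented surface, and let
$F\simeq S^1\times[0,\infty)$ be embedded in its interior. Suppose that
the set $E$ of limit points of the end of $F$ lies in
$\op{int}(\Sigma)\setminus F$. A {\em crosscut\/} is an embedded arc
with interior in $F$ and endpoints in $E$.

If $E$ is not a single point, then the theory of prime ends
\cite{mather,kln} compactifies $F$ to a closed annulus by adding a
circle at infinity, with the following two properties. First, a
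homeomorphism between neighborhoods of $E$ which preserves the end of
$F$ induces a homeomorphism near this circle. Second, each point of the
circle has a neighborhood basis consisting of regions cut off by
crosscuts whose diameters in $\Sigma$ tend to zero. Step 1 below is an
argument of Cartwright and Littlewood \cite{cl}, adapted to a 2-form
with zeroes.

\begin{lemma}
\label{lem:end}
Let $\omega$ be a 2-form on $\Sigma$. Let $\psi$ be an
orientation-preserving diffeomorphism between neighborhoods of $E$
which preserves $\omega$ and the end of $F$. Suppose that:
\begin{description}
\item{(i)} $\psi$ has no fixed point in $E$.
\item{(ii)} No path in the zero set of $\omega$ joins $F$ to $E$.
\end{description}
Then in $F\cup\{\infty\}$, the point $\infty$ is an isolated fixed
point of $\psi$ of index $1$.
\end{lemma}

\begin{proof}
By (i), $E$ is not a single point.

{\em Step 1.\/} We show that $\psi$ fixes no point of the circle at
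infinity. Suppose it fixes one. Let $D_i\subset F$ be regions as above
shrinking to this point, cut off by crosscuts $a_i$. After passing to a
subsequence, the $a_i$ converge to a point of $E$. So by (i), $a_i$ and
$\psi(a_i)$ are disjoint when $i$ is large.

The connected sets $D_i$ and $\psi(D_i)$ intersect, their union is not
all of $F$, and their frontiers in $F$ are connected and disjoint.
Hence one contains the other. They have the same finite
$|\omega|$-area, so $\omega$ vanishes on the open region between the
two crosscuts. By continuity it vanishes along $a_i$, contradicting
(ii).

{\em Step 2.\/} Collapse the circle at infinity to the origin of a
complex coordinate $z$, so that $\arg z$ extends to a coordinate on the
circle. By Step 1, $\arg\psi(z)\neq\arg z$ for small $z\neq0$. Thus
$\psi(z)-z$ is never a nonnegative multiple of $z$, and so it has
winding number $1$ around the origin.
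\end{proof}

\section{Invariant sets with no closed orbit}
\label{sec:aperiodic}

We now prove Theorem~\ref{thm:section}. Reversing the orientation of
$Y$ interchanges $Y_+$ and $Y_-$, so we may assume that $K$ is a
nonempty subset of $\overline{Y_+}$.

\subsection{Changing the sign on $Y_-$}

\begin{lemma}
\label{lem:flip}
There are a continuous 1-form $\beta$ on $Y$, smooth on $\op{int}(Z)$,
and a smooth vector field $X'$, equal to $X$ outside a compact subset
of $Y_-$, such that
\[
\beta(X')>0,\qquad d\beta=|f|\,\iota_{X'}\mu.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cutoff} with $G=Y_-$, and set
$\beta'=\lambda-2\nu$. This form is smooth away from the frontier of
$Y_-$. If $\epsilon$ is small then $\beta'(X)>0$, and
\[
d\beta'=|f|\,\iota_X\mu+2\eta.
\]
So on $Y_-$, the pair $(\beta',\iota_X\mu)$ is an almost contact
structure which is a positive contact structure away from the compact
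support of $\eta$.

By the relative $h$-principle of Eliashberg \cite{eliashberg}, in the
form \cite[Thm.\ 1.1]{bem}, an almost contact structure which is
contact near a closed set is homotopic relative to that set to a
contact structure. Hence $Y_-$ has a positive contact form which agrees
with $\beta'$ outside a compact set. Let $\beta$ be this form on $Y_-$
and $\beta'$ elsewhere. Define $X'$ on $Y_-$ by the required formula
for $d\beta$, and let $X'=X$ elsewhere.
\end{proof}

Note that $X'=X$ near $K$. For the rest of this section we use a metric
with $|X'|=1$, and we put
\[
\rho(y)=\op{dist}(y,Y\setminus Z).
\]
This function vanishes on $K$.

\subsection{Smoothing}

We regularize $\beta$ by de Rham's method \cite{derham}. Choose vector
fields $v_1,\ldots,v_q$ which span $TY$ at every point, and for
$a\in\R^q$ let $g_a$ be the time one flow of $\sum a_iv_i$. Let $\chi$
be a smooth function on $\R^q$ with integral $1$ which is positive on
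the open unit ball and zero elsewhere. For small $r>0$ define
\[
\beta_r=\int g_{ra}^*\beta\;\chi(a)\,da.
\]
This form is smooth, because $a\mapsto g_{ra}(y)$ is a submersion on
the unit ball for each $y$. Also $\beta_r\to\beta$ uniformly as
$r\to0$.

Define a vector field $V_r$ and a function $h_r\ge0$ by
\[
d\beta_r=\iota_{V_r}\mu,\qquad
h_r\mu=\int g_{ra}^*(|f|\mu)\,\chi(a)\,da.
\]
We have $g_{ra}^*X'=X'+O(r)$. Moreover the points $g_{ra}(y)$ with
$|a|<1$ cover a ball around $y$ of radius proportional to $r$. So there
are constants $r_0,b,C>0$ such that for $r\le r_0$,
\begin{equation}
\label{eqn:smooth}
|V_r-h_rX'|\le Crh_r,\qquad\text{and}\qquad h_r>0\ \text{ on }\
\{\rho\le br\}.
\end{equation}
Let $\kappa=\frac12\min\beta(X')$. After decreasing $r_0$, each $V_r$
takes values in the convex cone
\begin{equation}
\label{eqn:cone}
\{v\mid\beta(v)\ge\kappa|v|\}
\end{equation}
and is nonzero wherever $h_r>0$.

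Next we spread this positivity along the leaves of $\op{Ker}\beta$ in
$\op{int}(Z)$. The idea comes from the theory of confoliations
\cite{et}, which is also used in \cite{rechtman}.

\begin{lemma}
\label{lem:spread}
There is a smooth 1-form $\beta_*$ with $\beta\wedge d\beta_*>0$ on all
of $Y$.
\end{lemma}

\begin{proof}
The form $\beta\wedge d\beta_{r_0}$ is nonnegative. The open set $O$ on
which it is positive contains $\overline{Y\setminus Z}$. Let
$y\notin O$, and let $D$ be the component of $\op{int}(Z)$ containing
$y$. The frontier of $D$ is nonempty and lies in $O$. So $D$ meets $O$,
and $D\setminus O$ is compact. On $D$ the form $\beta$ is smooth,
closed, and nonvanishing. Let $\mathcal L$ be the leaf of
$\op{Ker}(\beta|_D)$ through $y$.

Claim: $\mathcal L$ meets $O$.

Proof of Claim: The vector field $X/\beta(X)$ on $D$ is complete. Its
flow $\Psi_t$ preserves $\beta$ and so permutes the leaves. The
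saturations of leaves under $\Psi_t$ are open and partition $D$, so
$\bigcup_t\Psi_t(\mathcal L)=D$. Consider the group of those $t$ with
$\Psi_t(\mathcal L)=\mathcal L$. If it is dense in $\R$, then
$\mathcal L$ is dense in $D$ and we are done. If it is discrete, then
$\mathcal L$ is properly embedded in $D$. In this case, if $\mathcal L$
missed $O$ it would be compact. Some compact leaf $\Psi_t(\mathcal L)$
would then meet $O$. The integral of $d\beta_{r_0}$ over this leaf
would be positive, contradicting Stokes' theorem.

The flow of a vector field which is tangent to the leaves and has
compact support in $D$ preserves $\beta$. By the claim, some
composition $g$ of such flows takes $y$ into $O$. Then
\[
\beta\wedge d(g^*\beta_{r_0})=g^*(\beta\wedge d\beta_{r_0})
\]
is nonnegative everywhere and positive at $y$. By compactness we can
take $\beta_*$ to be the sum of $\beta_{r_0}$ and finitely many forms
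$g^*\beta_{r_0}$.
\end{proof}

Write $d\beta_*=\iota_{V_*}\mu$, and decrease $\kappa$ so that $V_*$
also lies in the cone \eqref{eqn:cone}.

\subsection{A bounded sequence of contact forms}

\begin{lemma}
\label{lem:contact}
There are a constant $\Lambda$ and contact forms $\lambda_n$ for
$n\ge n_0$, with Reeb vector fields $R_n$, such that:
\begin{description}
\item{(a)} $|\hat R_n-X'|\le\Lambda(\rho+2^{-n})$.
\item{(b)} $|\lambda_n|\le\Lambda$ and $|R_n|\le\Lambda$.
\item{(c)} Some diffeomorphism pulls $\lambda_n$ back to
$e^u\lambda_{n_0}$ with $u\le\Lambda$.
\end{description}
\end{lemma}

\begin{proof}
Let $r_j=2^{-j}r_0$, and define
\[
\lambda_n=t_0\beta_*+\sum_{j=1}^nt_j\beta_{r_j},\qquad
V=t_0V_*+\sum_{j=1}^nt_jV_{r_j},
\]
so that $d\lambda_n=\iota_V\mu$. Here $t_n=1$, and the positive numbers
$t_{n-1},\ldots,t_0$, which depend on $n$, are chosen in this order. By
\eqref{eqn:smooth} we can take them so small that their sum is at most
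$2^{-n}$ and, for $j=1,\ldots,n$,
\begin{equation}
\label{eqn:weights}
t_0|V_*|+\sum_{0<i<j}t_i|V_{r_i}|\le r_jt_jh_{r_j}
\quad\text{on }\{\rho\le br_j\}.
\end{equation}

Now $\lambda_n\to\beta$ uniformly, so $|\lambda_n-\beta|\le\kappa/2$
for all $n\ge n_0$, if $n_0$ is large. The vector field $V$ lies in the
cone \eqref{eqn:cone}, and it is nowhere zero because $t_0>0$. Hence
$\lambda_n(V)\ge\kappa|V|/2>0$. So $\lambda_n$ is a positive contact
form, with $R_n=V/\lambda_n(V)$ and $|R_n|\le2/\kappa$. This proves (b).

For the same reason, each form
$\lambda^s=(1-s)\lambda_{n_0}+s\lambda_n$ with $0\le s\le1$ is a contact
form, and its Reeb vector field satisfies $|R^s|\le2/\kappa$. Gray's
theorem gives an isotopy $\psi_s$ with
$\psi_s^*\lambda^s=e^{u_s}\lambda_{n_0}$, where $u_0=0$ and
\[
\partial_su_s=\big((\lambda_n-\lambda_{n_0})(R^s)\big)\circ\psi_s.
\]
The right side is at most $2$, which proves (c).

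To prove (a), let $H_j=\sum_{i\ge j}t_ih_{r_i}$. On $\{\rho\le br_j\}$,
equations \eqref{eqn:smooth} and \eqref{eqn:weights} give
$|V-H_jX'|\le(C+1)r_jH_j$, and therefore
\[
|\hat R_n-X'|\le2(C+1)r_j.
\]
At a point with $\rho\le br_1$, apply this with the largest $j\le n$
such that $\rho\le br_j$. At any other point, (a) holds as soon as
$\Lambda\ge2/(br_1)$.
\end{proof}

\subsection{No short orbits near $K$}

The next lemma uses the fact that the bound in
Lemma~\ref{lem:contact}(a) is linear in $\rho$.

\begin{lemma}
\label{lem:short}
For each $\ell>0$ there is $\epsilon>0$ with the following property. If
$\gamma$ is a closed unit speed curve of length at most $\ell$ with
\[
|\gamma'-X'(\gamma)|\le\Lambda\rho(\gamma)+\epsilon,
\]
then $\gamma$ does not meet the open $\epsilon$-neighborhood of $K$.
\end{lemma}

\begin{proof}
Otherwise there are such curves $\gamma_i$, for $\epsilon_i\to0$, with
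$\gamma_i(0)\to y\in K$. Embed $Y$ isometrically in a Euclidean space,
and let $d_i(t)$ be the Euclidean distance from $\gamma_i(t)$ to
$\Phi_t(y)$. The curve $\Phi_t(y)$ is an orbit of $X'$ along which
$\rho=0$. Since $X'$ and $\rho$ are Lipschitz, it follows that
$d_i'\le C'd_i+\epsilon_i$ almost everywhere, with $C'$ independent of
$i$. By Gronwall's inequality, $\gamma_i(t)\to\Phi_t(y)$ uniformly for
$t\in[0,\ell]$.

The lengths of the $\gamma_i$ are bounded away from zero, since the
limit is not constant. So $\Phi_T(y)=y$ for some $T\in(0,\ell]$. But
$K$ contains no closed orbit.
\end{proof}

\subsection{Existence of a section}

\begin{proof}[Proof of Theorem~\ref{thm:section}.]
Suppose that $K$ has no section. We obtain a contradiction in three
steps.

{\em Step 1.\/} We fix the constants. Let $L$ be given by
Proposition~\ref{prop:link} for $\alpha_0=e^{\Lambda+1}\lambda_{n_0}$.
Let $\epsilon$ be given by Lemma~\ref{lem:short} for $\ell=2\Lambda L$,
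and let $N$ be the open $\epsilon$-neighborhood of $K$. For small
$\delta>0$, let $c_j$ and $w_j$ be given by Lemma~\ref{lem:pseudo}, and
choose $n\ge n_0$ with $2^{-n}<\delta$. Below, the constants $C_1,C_2$
do not depend on $\delta$ or $n$.

{\em Step 2.\/} We turn the curves $c_j$ into Reeb orbits. Write
$\xi=\op{Ker}\lambda_n$. By Lemma~\ref{lem:contact}(a), the unit
tangent vector of $c_j$ is within $(1+2\Lambda)\delta$ of $\hat R_n$.
So by Lemma~\ref{lem:contact}(b), if $\delta$ is small we can
parametrize $c_j$ so that
\[
c_j'=R_n+\zeta,\qquad \zeta\in\xi,\qquad |\zeta|\le C_1\delta.
\]

For any function $v$, the Reeb vector field of $e^v\lambda_n$ is
$e^{-v}(R_n+\zeta_v)$, where $\zeta_v\in\xi$ is determined by
$d\lambda_n(\zeta_v,\cdot)=dv$ on $\xi$. Fix a cutoff function $\chi_0$
which equals $1$ near $0$ and vanishes on $[1,\infty)$. For small
$\tau>0$, define $v$ in disjoint tubular neighborhoods of the $c_j$ by
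\[
v\big(\exp_{c_j(t)}z\big)=\chi_0(|z|/\tau)\,d\lambda_n(\zeta(t),z),
\qquad z\in\xi_{c_j(t)},
\]
and extend it by zero. Along $c_j$ we have $v=0$ and $\zeta_v=\zeta$.
So $c_j$ is a Reeb orbit of $e^v\lambda_n$.

We have $v=O(\tau)$ and
\[
\big|dv|_\xi\big|\le(1+\max|\chi_0'|)\,C_1\delta\,
\big|d\lambda_n|_\xi\big|+O(\tau),
\]
where the $O(\tau)$ terms depend on $n$ and on the $c_j$. Since $\xi$
has rank two, $|\zeta_v|$ is the ratio of the norms of $dv|_\xi$ and
$d\lambda_n|_\xi$. Choosing $\tau$ last, we get $|v|\le\delta$ and
$|\zeta_v|\le C_2\delta$ everywhere, however small $d\lambda_n$ may be.

{\em Step 3.\/} Multiply $e^v\lambda_n$ by a generic function which is
$C^\infty$-close to $1$ and equal to $1$ to first order along the
$c_j$. This gives a nondegenerate contact form $\alpha$ for which the
$c_j$ are still Reeb orbits. (The 2-jet of the function along $c_j$ is
used to make $c_j$ and its iterates nondegenerate.) If $\delta$ was
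chosen small enough, then $\alpha\le e\lambda_n$, and the Reeb vector
field $R$ of $\alpha$ satisfies
\[
|R|\le2\Lambda,\qquad|\hat R-X'|\le\Lambda\rho+\epsilon.
\]
By Lemma~\ref{lem:short}, no Reeb orbit of $\alpha$ of period at most
$L$ meets $N$. By Lemma~\ref{lem:contact}(c),
Proposition~\ref{prop:link} applies to $\alpha$. It says that
$\sum_jw_j[c_j]\neq0$ in $H_1(N;\R)$, contrary to the choice of the
$c_j$.
\end{proof}

\section{The Weinstein conjecture for geodesible vector fields}
\label{sec:conclusion}

We prove Theorem~\ref{thm:main} in
\S\S\ref{sec:warmup}--\ref{sec:annuli}, and we deduce
Theorems~\ref{thm:boundary} and~\ref{thm:two} in \S\ref{sec:boundary}.

\subsection{Examples and a warmup case}
\label{sec:warmup}

We begin with the ``if'' part of Theorem~\ref{thm:main}. On
$T^2\times[0,1]$, with $z$ the last coordinate, consider
\[
X=v(z)+a(z)\partial_z,\qquad\lambda=l(z),
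\]
where $v(z)\in\R^2$ and $l(z)\in(\R^2)^*$ satisfy $l(v)=1$, and
$a\ge0$. Then $\iota_Xd\lambda=al'-l'(v)\,dz$. So
\eqref{eqn:geodesible} holds if $(v,l)$ is a concatenation of moves of
the following two kinds, with $(v,l)$ constant and $a=0$ near the ends
of each move.
\begin{itemize}
\item Keep $v$ fixed, vary $l$, and take $a=0$.
\item Keep $l$ fixed, vary $v$, and take $a>0$ on an interval containing
the support of $v'$.
\end{itemize}

Let $A\in SL_2\Z$. Choose $(v_0,l_0)$ with $v_0$ of irrational slope,
and let $(v_1,l_1)=(Av_0,l_0A^{-1})$. Choose $v_2$ of irrational slope
and parallel to neither $v_0$ nor $v_1$. There are covectors $m_i$ with
$m_i(v_i)=m_i(v_2)=1$ for $i=0,1$. The moves
\[
(v_0,l_0)\to(v_0,m_0)\to(v_2,m_0)\to(v_2,m_1)\to(v_1,m_1)\to(v_1,l_1)
\]
define a geodesible vector field on the $T^2$-bundle obtained by gluing
the two boundary tori by $A$. The glued torus is invariant, and $z$ is
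monotone along the orbits in its complement. So a closed orbit would
lie in a torus on which $a=0$. But on each such torus $v$ has
irrational slope.

From now until \S\ref{sec:boundary}, assume that $X$ is a geodesible
vector field on $Y$ with no closed orbit. If $Y$ itself has a section,
then $Y$ is the mapping torus of a diffeomorphism of a closed connected
surface with no periodic points. By Lemma~\ref{lem:zeta} the surface is
a torus, and we are done. So we also assume that $Y$ has no section.

\subsection{The region where $f$ vanishes}
\label{sec:flat}

By Corollary~\ref{cor:Z}, we can choose $\Omega$, $p$, and $\Sigma$ for
the set $Z$ as in \S\ref{sec:criteria}. Let $Z'$ be the union of $Z$
with all components of $Y\setminus Z$ that are contained in
$\op{int}(\Omega)$. Then $Z'$ is compact and invariant, and $dp$ is a
section of it. In particular $Z'\neq Y$. No component of
$Y\setminus Z'$ is contained in $\op{int}(\Omega)$.

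Let $P=Z'\cap\Sigma$. The return map $\phi$ is defined on an open
neighborhood $O$ of $P$ in $\op{int}(\Sigma)$, by orbit segments in
$\op{int}(\Omega)$. It permutes the connected components of $P$.

\begin{lemma}
\label{lem:finite}
The set $\Sigma\setminus P$ has finitely many components.
\end{lemma}

\begin{proof}
Each component has positive area, and the total area is finite. Only
finitely many components meet the compact set $\Sigma\setminus O$. If
$G$ is a component contained in $O$, then $\phi(G)$ is a connected open
subset of $\Sigma\setminus P$ with frontier in $P$. So $\phi(G)$ is
again a component, with the same area.

Suppose that all forward iterates of $G$ lie in $O$. They have equal
area, so one of them is periodic. Its saturation under the flow is then
a component of $Y\setminus Z'$ contained in $\op{int}(\Omega)$, which
is impossible. Thus every component has the same area as one which
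meets $\Sigma\setminus O$. The areas are therefore bounded below, and
the lemma follows.
\end{proof}

We use \v{C}ech cohomology with rational coefficients. By Alexander
duality, $\check H^1(P)\simeq H_1(\Sigma,\Sigma\setminus P)$, which is
finite dimensional by Lemma~\ref{lem:finite}. Each component $Q$ of $P$
has arbitrarily small neighborhoods which are open and closed in $P$.
By continuity of \v{C}ech cohomology, this has two consequences. The
group $\check H^i(P)$ surjects onto the direct sum of any finite
collection of the groups $\check H^i(Q)$; and a class in
$\check H^1(P)$ which vanishes on every component is zero. In
particular each $\check H^1(Q)$ is finite dimensional, and only
finitely many of them are nonzero. The components with
$\check H^1(Q)\neq0$ are therefore periodic under $\phi$.

No component $Q$ is open in $\Sigma$. Indeed such a component would be
a closed surface, hence periodic, and its saturation would be all of
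$Y$. By duality again, $\Sigma\setminus Q$ has finite dimensional
homology. So it has a finite number $k\ge1$ of ends, and these have
disjoint neighborhoods $F_1,\ldots,F_k\simeq S^1\times[0,\infty)$. The
union
\[
S=Q\cup F_1\cup\cdots\cup F_k
\]
is a compact connected surface with $k$ boundary circles, and
$H^1(S)\simeq\check H^1(Q)$.

\begin{lemma}
\label{lem:annular}
If $Q$ is not periodic, then $S$ is a disk. If $Q$ is periodic, then
$S$ is an annulus. In the latter case the saturation $K$ of $Q$ under
the flow has arbitrarily small neighborhoods $N\simeq T^2\times I$ such
that $N\setminus K$ consists of two collars $T^2\times[0,1)$.
\end{lemma}

\begin{proof}
If $Q$ is not periodic then $H^1(S)=0$, so $S$ is a disk.

Suppose $Q$ has minimal period $m$. Cap off $S$ to a closed surface
$\widehat S$, so that $\widehat S\setminus Q$ is a union of open disks
$D_1,\ldots,D_k$. The germ of $\phi^m$ at $Q$ permutes the ends of
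these disks by a permutation $\pi$. By the Schoenflies theorem, this
germ extends to an orientation-preserving diffeomorphism $\psi$ of
$\widehat S$.

The fixed points of $\psi^n$ lie in those disks $D_i$ with
$\pi^n(i)=i$. For such an $i$, Lemma~\ref{lem:end} applies to
$\phi^{mn}$ and $F_i$, with $\omega=d\lambda|_\Sigma$. Condition (ii)
holds because $Q$ is a component of $P\supset Z\cap\Sigma$. On the
sphere $D_i\cup\{\infty\}$, the total index of $\psi^n$ is $2$ and the
index at $\infty$ is $1$. So $D_i$ contributes $1$ to the Lefschetz
number of $\psi^n$. By Lemma~\ref{lem:zeta}, $\widehat S$ is a sphere,
$k=2$, and $\psi$ preserves each $D_i$.

The flow identifies a neighborhood of $K$ in $Y$ with a neighborhood of
the mapping torus of $\psi|_Q$ in the mapping torus of $\psi$. There
the complement of $K$ consists of two orientable $\R^2$-bundles over
$S^1$. Trivialize these, and remove from each the product of $S^1$ with
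a large open disk. What remains is an annulus bundle over $S^1$ whose
monodromy preserves the orientation and each boundary circle. This is
the required $N$.
\end{proof}

It follows that there are only finitely many periodic components. Let
$P_1$ be their union, and let $Z_1$ be the saturation of $P_1$, which
is compact. We note two facts:
\begin{description}
\item{(Z1)} $Z'\setminus Z_1\subset Z$.
\item{(Z2)} No path in $Z'$ joins $Z'\setminus Z_1$ to $Z_1$.
\end{description}
To see (Z1), note that $Z'\setminus Z$ is open. So a component of $P$
which meets it has positive area, and is therefore periodic. To see
(Z2), lift the path to the infinite cyclic cover $P\times\R$ of $Z'$
and project it to $P$.

Choose disjoint neighborhoods $N_i$ of the components of $Z_1$ as in
Lemma~\ref{lem:annular}. Let $W$ be a component of $Y\setminus Z_1$.
Then $M=W\setminus\bigcup_i\op{int}(N_i)$ is a compact manifold whose
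boundary is a union of tori, and $W\simeq\op{int}(M)$. It remains to
show that $M\simeq T^2\times I$.

\subsection{The sign of $f$ on the remaining pieces}

\begin{lemma}
\label{lem:sign}
The set $W\setminus Z$ is nonempty, and it is contained in $Y_+$ or in
$Y_-$.
\end{lemma}

\begin{proof}
By the remarks after Lemma~\ref{lem:finite}, restriction from $P$ to
$P_1$ is surjective on $\check H^0$ and injective on $\check H^1$.
Therefore
\[
H_1(\Sigma\setminus P_1,\Sigma\setminus P)\simeq\check H^1(P,P_1)=0.
\]
So for each component $G$ of $\Sigma\setminus P_1$, the set
$G\setminus P$ is connected, and $f$ has a single sign on it.

Assign this sign to each nonperiodic component $Q\subset G$ of $P$.
Every neighborhood of $Q$ meets $G\setminus P$, and the flow preserves
the sign of $f$. So $Q$ and $\phi(Q)$ receive the same sign. In this
way the sign of $f$ on $Y\setminus Z'$ extends to a flow-invariant
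function $Y\setminus Z_1\to\{\pm1\}$. It is locally constant, because it
is constant on each $G$. Hence it is constant on $W$. The lemma now
follows from (Z1) and the fact that each such $G\setminus P$ is
nonempty.
\end{proof}

After reversing the orientation of $Y$ if necessary, we may assume that
$W\setminus Z\subset Y_+$.

\subsection{The remaining pieces fiber over $S^1$}

\begin{lemma}
\label{lem:W}
The compact invariant set $\overline W$ has a section.
\end{lemma}

\begin{proof}
We first describe $\overline W\setminus\overline{Y_+}$. Any ball around
a frontier point of $W$ contains a path which runs in $W$ until it ends
on $Z_1$. By (Z2) this path meets $W\setminus Z$. So the frontier of
$W$ lies in $\overline{Y_+}$.

The open set $W\setminus\overline{Y_+}$ lies in $Z'\setminus Z_1$. It
is the saturation of the interiors of the nonperiodic components
$Q\subset W$ of $P$. Such a $Q$ lies in a disk $S$ with $S\setminus Q$
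connected, so each component of $\op{int}(Q)$ is an open disk. The
iterates of $Q$ are disjoint. Thus
$\overline W\setminus\overline{Y_+}$ is a disjoint union of open
``tubes'' $\R^2\times\R$, on each of which the flow is translation of
the second factor.

By Theorem~\ref{thm:section}, there is a closed 1-form $\theta$ on an
open neighborhood $O_+$ of $\overline{Y_+}$, with $\theta(X)\ge1$ on
$O_+$. The compact set $\overline W\setminus O_+$ meets only finitely
many tubes, each in a compact set. In each of these tubes, enclose this
compact set in the interior of a closed ball with simply connected
complement. Outside the ball $\theta$ is exact, so by extending a
primitive we can redefine $\theta$ inside the ball as a closed form.

The result is a closed form near $\overline W$. Each orbit in
$\overline W$ spends a uniformly bounded total time in the balls, and
elsewhere $\theta(X)\ge1$. Now apply Lemma~\ref{lem:average}.
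\end{proof}

\subsection{The fibers are annuli}
\label{sec:annuli}

Let $\Sigma'$ be the surface associated in \S\ref{sec:criteria} to a
section of $\overline W$. Then $W$ is the mapping torus of the return
map on the open set $W\cap\Sigma'$. Since $W$ is connected, the return
map permutes the components of $W\cap\Sigma'$ transitively. They all
have the same area, which is positive by Lemma~\ref{lem:sign}. So there
are finitely many of them. Let $F$ be one of them, and let $\psi$ be
the first iterate of the return map which preserves $F$. Then $W$ is
the mapping torus of $\psi|_F$. Since $Y$ has no section, $W\neq Y$,
and so $F$ is not compact.

We show that $F$ has finite type by Milnor's argument \cite{milnor}.
The manifold $F\times\R$ is an infinite cyclic cover of
$W\simeq\op{int}(M)$. So the groups $H_i(F;\Q)$ are finitely generated
modules over $\Q[t^{\pm1}]$, and the alternating sum of their ranks is
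$\chi(M)=0$. Here $H_0$ has rank zero and $H_i=0$ for $i\ge2$. Hence
$H_1(F;\Q)$ is a finitely generated torsion module, and so it is finite
dimensional over $\Q$.

Thus $F$ is a closed surface $\widehat F$ with a finite nonempty set of
punctures removed. The map $\psi$ extends to a homeomorphism of
$\widehat F$ whose only periodic points are the punctures. The limit
set in $\Sigma'$ of each end of $F$ lies in
$\overline W\setminus W\subset Z_1$. So by (Z2), Lemma~\ref{lem:end}
shows that a puncture has index $1$ for every iterate of $\psi$ which
fixes it. By Lemma~\ref{lem:zeta}, $F$ is an annulus and $\psi$
preserves each of its ends.

Therefore $W\simeq T^2\times\R$. The compact oriented manifold $M$ is
then irreducible with fundamental group $\Z^2$, so
$M\simeq T^2\times I$. We have now cut $Y$ along finitely many tori
into copies of $T^2\times I$. Since $Y$ is closed and connected, these
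are arranged in a cycle, and $Y$ is a $T^2$-bundle over $S^1$. This
proves Theorem~\ref{thm:main}.

\subsection{The theorems on boundaries and on two orbits}
\label{sec:boundary}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}.]
Let $Y$ be the double of $M$. Choose collar coordinates
$(x,r)\in\partial M\times[0,1)$ on $M$ and
$(x,s)\in\partial M\times(-1,1)$ on $Y$, and give $Y$ the smooth
structure in which the fold map $Y\to M$ is $r=s^2$. Since $X$ is
tangent to $\partial M$, in the collar it has the form
$v(x,r)+r\,a(x,r)\partial_r$, with $v$ tangent to the first factor. It
lifts to the smooth vector field
\[
v(x,s^2)+\tfrac12s\,a(x,s^2)\partial_s.
\]
The lift and the pullback of $\lambda$ satisfy \eqref{eqn:geodesible},
and the lift has no closed orbit. Each component $T$ of $\partial M$ is
an invariant torus. The form $d\lambda$ restricts to zero on $T$, so
its pullback to $Y$ vanishes at the points of $T$. That is,
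$T\subset Z$.

If $Y$ has a section, then $M$ is the mapping torus of a diffeomorphism
of a compact connected surface with boundary which has no periodic
points. Collapse each boundary circle to a point. These points have
index $1$ for all iterates which fix them, by Step 2 in the proof of
Lemma~\ref{lem:end}. So Lemma~\ref{lem:zeta} gives
$M\simeq T^2\times I$.

Otherwise we are in the situation of \S\ref{sec:flat}. The intersection
$T\cap\Sigma$ is a finite union of circles permuted by $\phi$. So each
circle lies in a periodic component $Q$, and $T$ lies in some $N_i$.
The circle is essential in the annulus $S$. Otherwise it would bound a
periodic disk in $Q$, and Brouwer's theorem would give a closed orbit.
Also $T$ contains a loop on which $p$ has nonzero degree. Hence $T$ is
incompressible in $N_i\simeq T^2\times I$, and so it is isotopic to a
fiber of the bundle found in \S\ref{sec:annuli}. Disjoint tori of this
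kind cut $Y$ into copies of $T^2\times I$, and $M$ is one of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}.]
Let $M$ be obtained from $Y$ by replacing each embedded closed orbit
with its bundle of normal rays. The vector field $X$ lifts smoothly to
$M$, and the lift is tangent to $\partial M$. Together with the
pullback of $\lambda$ it satisfies \eqref{eqn:geodesible}. On each
boundary torus, the return map is the action of the linearized return
map on rays, which is conjugate to an irrational rotation. So the lift
has no closed orbit, and $M\simeq T^2\times I$ by
Theorem~\ref{thm:boundary}. Thus there are two embedded closed orbits,
and $Y$ is a union of two solid tori with these orbits as cores.
\end{proof}

\end{document}
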